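# Intermittency for stochastic Navier–Stokes equations with transport noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider stationary solutions of the 3D and 2D Navier–Stokes equations in velocity form, stirred by a large-scale random force and advected by a Kraichnan noise of Hölder exponent $\alpha<1/2$. We prove that they are intermittent: in the inertial range, the flatness of the velocity increments reaches a negative power of the viscosity. For $\alpha<1/3$, the fourth order structure function exceeds its self-similar value by a power of the scale throughout the inertial range, and the flatness of the velocity gradient diverges as a power of the viscosity. The noise is fixed and may be arbitrarily weak. No smoothness or uniqueness of solutions is assumed.

## 1 Introduction

The small scales of a turbulent velocity field $u$ are commonly described by its structure functions $S_p(r)$, the $p$-th moments of the increments of $u$ over a distance $r$. Kolmogorov's 1941 theory postulates that the increments are self-similar in the inertial range. The flatness $S_4(r)/S_2(r)^2$ would then be bounded, uniformly in the scale and the viscosity. Experiments show instead that it grows at small scales, and that the flatness of $\nabla u$ grows with the Reynolds number. This is called intermittency [16, 21].

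The mathematical results on this phenomenon include constructions of special intermittent solutions [27] and theorems deriving it from hypotheses on the dissipation [10]; see the survey [11]. For a passive scalar in a white-in-time flow it was predicted by Kraichnan [22], and the exponents were computed by formal expansions in [8, 20]. For passive vectors with pressure, see the physics papers [3, 7].

Transport noise models the action of unresolved eddies on a fluid [26]. Galeati [17] showed that such a noise acts as a diffusion when it is concentrated on high modes, and Flandoli and Luo [15] applied this idea to the 3D vorticity equation. Luo [24] estimated the Stratonovich–Itô corrector in the presence of the Leray projection and proved enhanced dissipation for the 2D equations in velocity form. Agresti later obtained anomalous dissipation in 2D [1], and global regularity with high probability for the 3D velocity equations [2].

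For a Kraichnan noise, which acts on all scales, anomalous dissipation and regularization have been established for linear models [4, 12, 18, 29] and for 2D active scalars [9, 19, 25]. These results describe the mean transfer of energy to small scales. They do not tell whether the resulting cascade is self-similar.

We answer this question for the equations
$$
du+u\cdot\nabla u\,dt+\circ\,dW_t\cdot\nabla u+d\nabla p=\nu\Delta u\,dt+dF_t,\qquad \nabla\cdot u=0, \tag{1.1}
$$
on the torus of dimension 3 or 2. This is the velocity equation of [24], with a Kraichnan noise $W$ of exponent $\alpha$ and a large-scale force $F$. The noise moves energy through the scale $r$ at a rate comparable to $r^{2\alpha-2}S_2(r)$. A self-similar cascade with constant flux would therefore have $S_p(r)\sim r^{p(1-\alpha)}$, down to the dissipation scale $\nu^{1/(2\alpha)}$. We prove that self-similarity fails by a power, already for $p=4$. We know of no earlier proof of inertial-range intermittency for stationary solutions of the 3D Navier–Stokes equations, with or without transport noise.

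The moments of (1.1) do not satisfy closed equations, and the pressure rules out a representation of $u$ by particle trajectories. We therefore do not compute fourth moments. Instead we show that the local energy flux at scale $r$ is correlated with the noise at many larger scales.

With a probability that does not depend on $K$, the noise produces a fine shear inside a ball of radius $1/K$. The shear sends a fixed part of the local energy to much higher modes, and this energy then crosses the scale $r$ before it can leave the ball. Such bursts, at about $\log(1/r)$ different scales, can be placed in disjoint time intervals. A concentration inequality then forces a fixed part of $S_2(r)$ onto a set whose probability is a power of $r$.

The nonlinearity is handled by a dichotomy. Either $S_4(r)$ is already anomalously large, or it is small enough for (1.1) to be linearized over the relevant time.

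Several tools are borrowed. Energy estimates with multipliers of negative order come from [9, 18]. The inversion in Appendix A is the Zakharov transformation [30]. The moving frame of Section 4 is a version of the quasi-Lagrangian frame of [6].

For $\alpha<1/2$ the noise dominates the nonlinearity at small scales, and our results say nothing about the equations without transport noise. A scaling count suggests that they should extend to $\alpha<2/3$, where $1-\alpha$ meets Kolmogorov's exponent $1/3$. This remains open, as does the true value of the anomalous exponent.

Section 2 states the results and Section 3 collects the energy estimates. Section 4 constructs the bursts, and Section 5 proves the theorems. Two Fourier computations on the corrector are given in Appendix A.

### 1.1 Functional setting and noise

Let $\mathbb T^d=\mathbb R^d/(2\pi\mathbb Z)^d$, $d\in\{2,3\}$, with Lebesgue measure normalized to mass one, and let $|x|$ be the distance to the origin. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$, and $f=\sum_k\hat f_ke^{\mathrm ik\cdot x}$. The *spectrum* of $f$ is the support of $\hat f$. Fourier multipliers are denoted by their symbols.

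Let $P_k=I-k\otimes k/|k|^2$ and $P_0=I$. Since $\|P_k-P_{k'}\|$ is the sine of the angle between $k$ and $k'$,
$$
\max\{|k|,|k'|\}\,\|P_k-P_{k'}\|\le|k-k'|. \tag{1.2}
$$
This also holds if $k$ or $k'$ is zero. The Leray projection $\Pi$ has symbol $P_k$, and its range in real $L^2$ is denoted by $H$. For a divergence free field $\sigma$, the operator $T_\sigma f=\Pi(\sigma\cdot\nabla f)$ is skew-symmetric on $H$.

Throughout the paper,
$$
\alpha\in(0,1/2),\qquad s=2-2\alpha\in(1,2),\qquad q_l=|l|^{-d-2\alpha}\quad(l\in\mathbb Z^d\setminus\{0\}).
$$
The constants $c,C>0$, and those implied by $\lesssim$ and $\asymp$, depend only on $d$ and $\alpha$. Since $\alpha<1/2$,
$$
\sum_l q_l\min\{|l|,K\}\lesssim K^{s-1},\qquad K\ge1. \tag{1.3}
$$

The noise is $W(t,x)=\sum_\sigma\sigma(x)\beta^\sigma_t$, with independent standard Brownian motions $\beta^\sigma$. Here $\sigma$ runs over the fields
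$$
\sqrt{2q_l}\;a\cos(l\cdot x),\qquad \sqrt{2q_l}\;a\sin(l\cdot x),
$$
with one $l$ from each pair $\pm l$, and $a$ in an orthonormal basis of $l^\perp$. Thus
$$
\sum_\sigma\sigma(x)\otimes\sigma(y)=\sum_lq_lP_l\,e^{\mathrm il\cdot(x-y)}.
$$

The force is $F_t=\sum_\sigma c_\sigma\sigma\,b_t^\sigma$, where the $b^\sigma$ are further independent Brownian motions. The coefficients $c_\sigma$ depend only on $|l|$, and finitely many are nonzero. The energy input is $\varepsilon=\mathbb E\|F_1\|^2>0$. The laws of $W$ and $F$ are invariant under translations and under the group $\mathcal O$ of signed permutation matrices.

## 2 Main results

### 2.1 Stationary solutions

The Itô form of (1.1) is
$$
du+\Pi\,\mathrm{div}(u\otimes u)\,dt=(\nu\Delta+\mathcal S)u\,dt-\sum_\sigma T_\sigma u\,d\beta^\sigma+dF. \tag{2.1}
$$
The Stratonovich–Itô corrector $\mathcal S=\frac12\sum_\sigma T_\sigma^2$ has the symbol $-\frac12\sum_lq_l|P_lk|^2P_kP_{k+l}P_k$.

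**Definition 2.1.** Let $\nu>0$. A *stationary solution* is an adapted, weakly continuous, $H$-valued process $u$ with zero spatial mean, on a filtered probability space for which $(W,F)$ is a Wiener process, such that:

- (2.1) holds when tested with trigonometric polynomials;
- the law of $u_t$ does not depend on $t$;
- $2\nu\,\mathbb E\|\nabla u_t\|^2\le\varepsilon$.

Such solutions exist by the Galerkin method of Flandoli and Gatarek [14], because $2\langle\mathcal Sf,f\rangle+\sum_\sigma\|T_\sigma f\|^2=0$. They are the usual framework for inertial-range laws; see [5].

Let $D_yu(x)=u(x+y)-u(x)$, and let $B_r\subset\mathbb R^d$ be the ball of radius $r$. Define
$$
S_p(r)=\frac1{|B_r|}\int_{B_r}\mathbb E\int_{\mathbb T^d}|D_yu|^p\,dx\,dy,\qquad \mathrm{Fl}(r)=\frac{S_4(r)}{S_2(r)^2},
$$
$$
U=\Big(\mathbb E\int|u|^4dx\Big)^{1/4},\qquad r_\nu=\nu^{1/(2\alpha)}.
$$

### 2.2 Intermittency

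**Theorem 2.2 (Divergence of the flatness).** *Let $d\in\{2,3\}$ and $\alpha\in(0,1/2)$. There is $\delta=\delta(d,\alpha)>0$ with the following properties.*

*(i) There is $\nu_0=\nu_0(d,\alpha,F)>0$ such that every stationary solution with $\nu\le\nu_0$ satisfies*
$$
\sup\big\{\mathrm{Fl}(r):\ r_\nu\le r\le r_\nu^{1-2\alpha}\big\}\ge\nu^{-\delta}.
$$

*(ii) For every $L>0$ there is $r_0=r_0(d,\alpha,F,L)>0$ such that every stationary solution with $U\le L$ satisfies*
$$
S_4(r)\ge r^{4(1-\alpha)-\delta},\qquad \mathrm{Fl}(r)\ge r^{-\delta}\qquad\text{for all } r\in[r_\nu,r_0].
$$

Part (i) excludes self-similarity with any exponent, without any assumption on the solution. In part (ii) the bound on $U$ is a hypothesis. For rougher noise we obtain estimates at individual scales without it.

**Theorem 2.3 (Anomalous scaling).** *Let $d\in\{2,3\}$ and $\alpha\in(0,1/3)$. There are $\delta=\delta(d,\alpha)>0$ and $r_0=r_0(d,\alpha,F)>0$ such that every stationary solution with $r_\nu\le r_0$ has the following properties.*

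*(i) $S_4(r)\ge r^{4(1-\alpha)-\delta}$ for all $r\in[r_\nu,r_0]$.*

*(ii) $\mathrm{Fl}(r)\ge r^{-\delta}$ for all $r\in[r_\nu,r_0]$ with $S_2(r)\le r^{-(1-2\alpha)}$. The last condition always holds if $r\le\nu^{1/2}$.*

*(iii) The velocity gradient satisfies*
$$
\mathbb E\int|\nabla u|^4dx\ \ge\ \nu^{-\delta}\Big(\mathbb E\int|\nabla u|^2dx\Big)^2.
$$

By Hölder's inequality, $S_p/S_2^{p/2}\ge\mathrm{Fl}^{(p-2)/2}$ for $p\ge4$, so all higher moments are anomalous as well.

The results also hold for the noise $\sqrt\kappa\,W$ with any intensity $\kappa>0$, and with the same exponent. Indeed, $\kappa^{-1}u_{t/\kappa}$ then solves (1.1) with viscosity $\nu/\kappa$ and a rescaled force.

Both theorems are deduced from the following estimate.

**Theorem 2.4.** *Let $\gamma\in(0,s-1)$. There are $\delta_1=\delta_1(d,\alpha,\gamma)\in(0,\gamma]$ and $r_1=r_1(d,\alpha,\gamma,F)>0$ such that, for every stationary solution,*
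$$
r_\nu\le r\le r_1\quad\text{and}\quad U\le r^{-(s-1-\gamma)}\qquad\Longrightarrow\qquad S_4(r)\ge r^{2s-\delta_1}.
$$

## 3 Preparations

### 3.1 The corrector and the energy flux

For a bounded, even, real symbol $m$ and $f\in H\cap H^1$, Fourier expansion gives
$$
\sum_\sigma\langle T_\sigma f,mT_\sigma f\rangle+2\langle\mathcal Sf,mf\rangle=\langle f,(\mathcal Lm)f\rangle .
$$
Here $\mathcal Lm=\frac12\sum_\sigma[T_\sigma,[T_\sigma,m]]$ has the symbol
$$
\mathcal Lm(k)=\sum_lq_l|P_lk|^2\big(m(k+l)-m(k)\big)P_kP_{k+l}P_k .
$$

Fix a smooth nonincreasing function $\vartheta$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. From now on,
$$
m(z)=s\int_1^\infty\vartheta\Big(\frac{|z|}\lambda\Big)\frac{d\lambda}{\lambda^{s+1}}=\int_1^2\min\Big\{1,\frac{\rho^s}{|z|^s}\Big\}\,|\vartheta'(\rho)|\,d\rho,\qquad m_N(k)=m(k/N). \tag{3.1}
$$
This function is radially nonincreasing and equals 1 for $|z|\le1$. It satisfies $m(z)\le(2/|z|)^s$ and $|\nabla m(z)|\lesssim|z|^{-s-1}$.

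Put $\mu_N(k)=N^s\min\{|k|^2/N^2,1\}$ and
$$
\Phi_N(f)=\sum_k\mu_N(k)|\hat f_k|^2,\qquad \mathcal E_N(f)(x)=\frac{N^s}{|B_{1/N}|}\int_{B_{1/N}}|D_yf(x)|^2dy .
$$
By Parseval's identity, $\Phi_N(f)\asymp\int\mathcal E_N(f)\,dx$. The next result, proved in Appendix A, shows that this quantity measures the energy flux through the frequency $N$.

**Theorem 3.1.** *There is $N_0=N_0(d,\alpha)$ such that for all $N\ge N_0$ and $k\in\mathbb Z^d$,*
$$
\sum_lq_l|P_lk|^2\,|m_N(k+l)-m_N(k)|\lesssim\mu_N(k), \tag{3.2}
$$
$$
-\mathcal Lm_N(k)\ge c\,\mu_N(k)P_k. \tag{3.3}
$$
*In particular, $-\langle f,(\mathcal Lm_N)f\rangle\asymp\Phi_N(f)$ and $\sum_\sigma\|[T_\sigma,m_N]f\|^2\lesssim\Phi_N(f)$ for $f\in H$.*

If $\nu N^{2\alpha}\le1$ and $\Lambda\ge2$, splitting the frequencies at $\Lambda N$ gives
$$
\nu\langle\nabla f,m_N\nabla f\rangle\le\Lambda^2\Phi_N(f)+\frac2\Lambda\,\nu\|\nabla f\|^2. \tag{3.4}
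$$

### 3.2 The linear equation

Consider
$$
dv=(\nu\Delta+\mathcal S)v\,dt-\sum_\sigma T_\sigma v\,d\beta^\sigma. \tag{3.5}
$$
This equation is well posed in the variational sense [28, Chapter 4], with or without the additional term $dF$. Without the force, $\|v_t\|^2+2\nu\int_0^t\|\nabla v\|^2=\|v_0\|^2$ almost surely.

Suppose that $v\in L^2_{\omega,t}H^1$ solves (3.5) with the extra terms $-\Pi\,\mathrm{div}\,G\,dt+\iota\,dF$, where $G\in L^2_{\omega,t,x}$ and $\iota\in\{0,1\}$. Apply Itô's formula to each Fourier coefficient and sum. The sums converge absolutely, since $|k|m_N(k)\lesssim N$. We obtain
$$
\frac d{dt}\mathbb E\langle v,m_Nv\rangle=\mathbb E\Big[\langle v,(\mathcal Lm_N)v\rangle-2\nu\langle\nabla v,m_N\nabla v\rangle-2\langle m_Nv,\mathrm{div}\,G\rangle\Big]+\iota\varepsilon, \tag{3.6}
$$
where for $\iota=1$ we take $N$ larger than the frequencies of $F$. In particular, solutions of (3.5) itself satisfy
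$$
\mathbb E\int_0^\infty\Phi_M(v_t)\,dt\lesssim\mathbb E\|v_0\|^2\qquad\text{for all }M\ge N_0. \tag{3.7}
$$

### 3.3 The second order structure function

Let $u$ be a stationary solution and $p\in\{2,3,4\}$. The function $y\mapsto\|D_yu\|_{L^p(\Omega\times\mathbb T^d)}$ is subadditive. For $|y|\le r$, write $y=z+(y-z)$ and average over $z\in y/2+B_{r/2}$. Dividing a general $y$ into steps of length at most $r$, we get
$$
\mathbb E\int|D_yu|^pdx\lesssim(1+|y|/r)^pS_p(r),\qquad y\in\mathbb R^d. \tag{3.8}
$$
Since $u$ has zero mean, (3.8) and Definition 2.1 imply, for $r\le1$,
$$
U\lesssim r^{-1}S_4(r)^{1/4},\qquad S_2(r)\le\varepsilon r^2/\nu. \tag{3.9}
$$
If $U=\infty$, then $S_4\equiv\infty$ and all our lower bounds are trivial. We assume from now on that $U<\infty$.

**Lemma 3.2.** *For all $M$ larger than a constant depending on $d,\alpha,F$,*
$$
\mathbb E\Phi_M(u)\lesssim\varepsilon+MS_3(1/M).
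$$
*If in addition $\nu M^{2\alpha}\le1$, then $\varepsilon\lesssim\mathbb E\Phi_M(u)+MS_3(1/M)$.*

*Proof.* For an even Schwartz function $\varrho$ on $\mathbb R^d$, expanding the cube and using $\nabla\cdot u=0$ gives the identity of Duchon and Robert [13]:
$$
\langle\varrho*u,\mathrm{div}(u\otimes u)\rangle=\frac14\int_{\mathbb R^d}\nabla\varrho(y)\cdot\int D_yu\,|D_yu|^2dx\,dy .
$$
Take for $\varrho$ the kernel of $\vartheta(|k|/(\lambda M))$ with $\lambda\ge1$. By (3.8), the right-hand side is $O(\lambda MS_3(1/M))$ in $L^1(\Omega)$. Since $s>1$, the first formula in (3.1) yields
$$
|\mathbb E\langle m_Mu,\mathrm{div}(u\otimes u)\rangle|\lesssim MS_3(1/M).
$$
Now apply (3.6) to $u$. Its left-hand side vanishes. By (3.4) with $\Lambda=4$, when $\nu M^{2\alpha}\le 1$ the viscous loss is at most $32\,\mathbb E\Phi_M(u)+\varepsilon/2$; it is always nonnegative. Theorem 3.1 gives both claims. ∎

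**Lemma 3.3.** *Let $r$ be smaller than a constant depending on $d,\alpha,F$. If $S_2(r)\le r^{-(s-1)}$ and $\mathrm{Fl}(r)\le r^{-(s-1)/2}$, then $S_2(r)\lesssim\varepsilon r^s$.*

*Proof.* By the Cauchy–Schwarz inequality,
$$
r^{-1}S_3(r)\le r^{-1}S_2(r)\big(S_2(r)\mathrm{Fl}(r)\big)^{1/2}\le r^{(s-1)/4}\,r^{-s}S_2(r).
$$
Since $r^{-s}S_2(r)\asymp\mathbb E\Phi_{1/r}(u)$, this term can be absorbed in the first estimate of Lemma 3.2. ∎

## 4 Bursts of energy flux in the linear equation

Let $k_0$ be the unit vector parallel to $(1,2)$ if $d=2$, and to $(1,2,3)$ if $d=3$. Let $\mathsf B_\rho$ be the set of points within distance $\rho$ of $\pm k_0$. Fix $\rho\in(0,1/8)$ so small that, uniformly in $k\in\mathsf B_{2\rho}$:

- all coordinates of $k$ are bounded away from zero;
- the lines spanned by $Ok$ and $O'k$ make an angle bounded away from zero whenever $O,O'\in\mathcal O$ and $O'\ne\pm O$.

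Given an integer $K$, put $\bar\sigma=\sigma$ if the frequency $l$ of $\sigma$ satisfies $|l|\le K$, and $\bar\sigma=0$ otherwise. Let $X_{t',t}$ be the stochastic flow of
$$
dX=\sum_\sigma\bar\sigma(X)\,d\beta^\sigma.
$$
The sum is finite and $\sigma\cdot\nabla\sigma=0$, so this is a flow of measure preserving diffeomorphisms [23].

For $\chi\in C_c^\infty(\mathbb R^d)$ and $K$ large, we regard $\chi_K(x)=\chi(Kx)$ as a function on $\mathbb T^d$.

**Proposition 4.1.** *There are $\chi\in C_c^\infty(\mathbb R^d;[0,1])$, $n_0$ and $K_0$, depending only on $d,\alpha$, and for each integer $n\ge n_0$ a constant $B=B(d,\alpha,n)\ge1$, with the following property. Let $K\ge K_0$ be an integer, $N\ge2nK$, $\nu N^{2\alpha}\le1$, and*
$$
t_0=n^{-3}K^{-s},\qquad t_1=n^{-1}K^{-s}.
$$
*Then there exist*

- *a field $f_0\in H$ with $\|f_0\|=1$ and spectrum in $K\mathsf B_\rho$,*
- *a Borel function $Z$ of $W|_{[0,t_0]}$ with $0\le Z\le B$ and $\mathbb EZ=1$,*

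*such that the solution of (3.5) with $v_0=f_0$ satisfies $\int_0^{t_1}\mathcal R(\tau)\,d\tau\ge c$, where*
$$
\mathcal R(\tau)=\mathbb E\Big[Z\int\chi_K^2\big(x-X_{0,t_0+\tau}(0)\big)\,\mathcal E_N(v_{t_0+\tau})(x)\,dx\Big].
$$

It is essential that $c$ does not depend on $n$, and that $B$ does not depend on $K$, $N$ or $\nu$. The rest of this section proves the proposition.

### 4.1 The moving frame

Write $X_t=X_{0,t}(0)$ and $f_t(x)=v_t(x+X_t)$. Rotating the increments of each cosine–sine pair of Brownian motions by the angle $l\cdot X_t$, we obtain independent Brownian motions $\tilde\beta^\sigma$ with
$$
\sum_\sigma\sigma(x+X_t)\,d\beta^\sigma=\sum_\sigma\sigma(x)\,d\tilde\beta^\sigma .
$$
Let $\tilde\sigma=\sigma-\bar\sigma(0)$ and $\tilde T_\sigma=T_{\tilde\sigma}$. The operator $\bar\sigma(0)\cdot\nabla$ commutes with $T_\sigma$, because $a\perp l$. Itô's formula therefore gives
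$$
df=\tilde{\mathcal A}f\,dt-\sum_\sigma\tilde T_\sigma f\,d\tilde\beta^\sigma,\qquad \tilde{\mathcal A}=\nu\Delta+\frac12\sum_\sigma\tilde T_\sigma^2. \tag{4.1}
$$
Note that $\|f_t\|\le\|f_0\|$ almost surely, and that $\nu K^2\le K^s$.

We measure localization by $[h]=\|h\|+K\||x|h\|$. Since $|x|^2\asymp\sum_i|e^{\mathrm ix_i}-1|^2$, the norm $\||x|h\|$ is comparable to the $\ell^2$ norm of the discrete gradient of $\hat h$. Using (1.2), we obtain:

- $[\nabla h]\lesssim\lambda K[h]$ if the spectrum of $h$ lies in $\{|k|\le\lambda K\}$, $\lambda\ge1$;
- $[\Pi h]\lesssim[h]$ if the spectrum of $h$ lies in $\{|k|\ge K\}$.

Write $\tilde\sigma=\sqrt{2q_l}\,a\,\theta(x)$. Then $|\theta|\le2$, and $|\theta(x)|\le|l||x|$ if $|l|\le K$. Moreover $\tilde T_\sigma^2h=2q_l\,\Pi\theta\Pi\theta(a\cdot\nabla)^2h$. Thus (1.3) gives
$$
\|\tilde{\mathcal A}h\|\lesssim K^{s-2}[\nabla^2h]. \tag{4.2}
$$

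### 4.2 Transfer of energy to high modes

Let $\hat f_0(k)$ be a multiple of $\omega_0(k/K)P_k\mathrm e_1$, where $\omega_0\not\equiv0$ is a fixed even, real, smooth function supported in $\mathsf B_\rho$. Normalize so that $\|f_0\|=1$. For $K\ge K_0$ we have $[f_0]\lesssim1$.

**Lemma 4.2.** *One can choose $\chi$ and $n_0$ so that, for $n\ge n_0$, there is an event $E$, determined by $W|_{[0,t_0]}$, with $\mathbb P(E)\ge c\exp(-Cn^{d+4})$, on which*
$$
\sum_{nK/2\le|k|\le2nK}\big|\widehat{\Pi(\chi_Kf_{t_0})}_k\big|^2\ge c. \tag{4.3}
$$

*Proof.* **Step 1: a localized shear.** Let $\zeta$ be the average of the functions $e^{\mathrm ik\cdot x}$ over $|k|\le\rho_1K$, where $\rho_1\in(0,1)$ is a small constant. Then $\zeta(0)=1$, $|\zeta|\le1$, $|\nabla\zeta|\le\rho_1K$ and $\|\zeta\|^2\lesssim(\rho_1K)^{-d}$. Define the divergence free field
$$
V=\frac1{nK^2}(\mathrm e_2\partial_1-\mathrm e_1\partial_2)\big(\zeta\sin(nKx_1)\big)=\frac1K\zeta\cos(nKx_1)\,\mathrm e_2+V',\qquad |V'|\le\frac1{nK},
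$$
and put $g=-T_Vf_0$. The spectra of $V$ and $g$ lie within distance $3K$ of $\pm nK\mathrm e_1$. We claim that, uniformly in large $n$,
$$
[g]\lesssim1,\qquad\|T_Vg\|\lesssim1,\qquad\|g\|\ge c. \tag{4.4}
$$
The first bound follows from $[g]\lesssim\|V\|_\infty[\nabla f_0]$. The second follows from
$$
\|T_Vg\|\le K^{-1}\|\partial_2g\|+(nK)^{-1}\|\nabla g\|.
$$
For the third, note that $\|P_k-P_{\mathrm e_1}\|\le3/n$ within distance $3K$ of $\pm nK\mathrm e_1$. Hence
$$
\|g\|\ge\frac{\|\zeta P_{\mathrm e_1}\partial_2f_0\|}{\sqrt2\,K}-\frac Cn\ge\frac{\|P_{\mathrm e_1}\partial_2f_0\|}{\sqrt2\,K}-C\rho_1-\frac Cn .
$$
On the spectrum of $f_0$ we have $|k_1|,|k_2|\gtrsim K$, and $|P_{\mathrm e_1}e|\ge|k_1||e|/|k|$ for $e\perp k$. The first term on the right is therefore bounded below. Fixing $\rho_1$ small proves (4.4).

**Step 2: change of measure.** Let $\lambda\in(0,1)$ be a small constant and write $\lambda V/t_0=\sum_\sigma h_\sigma\sigma$. Only fields with $|l|>K$ occur, and for them $\tilde\sigma=\sigma$. Let $\mathbb Q$ have the density
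$$
\mathcal M=\exp\Big(\sum_\sigma h_\sigma\tilde\beta_{t_0}^\sigma-\frac{t_0}2\sum_\sigma h_\sigma^2\Big).
$$
Since $\|V\|^2\lesssim K^{-d-2}$,
$$
\log\mathbb E\mathcal M^2=t_0\sum_\sigma h_\sigma^2\lesssim t_0^{-1}(nK)^{d+2\alpha}K^{-d-2}\le n^{d+4}. \tag{4.5}
$$

By Girsanov's theorem, under $\mathbb Q$ equation (4.1) acquires the drift $-(\lambda/t_0)T_Vf$ on $[0,t_0]$. For $h\in\{f_0,g\}$, (4.2) gives $t_0\|\tilde{\mathcal A}h\|\lesssim1/n$. So, for $t\le t_0$,
$$
\mathbb E_{\mathbb Q}\langle f_t,h\rangle=\langle f_0,h\rangle+\frac\lambda{t_0}\int_0^t\mathbb E_{\mathbb Q}\langle f_{t'},T_Vh\rangle\,dt'+O(1/n).
$$
Taking $h=f_0$ and using $\|f_t\|\le1$, we find $\mathbb E_{\mathbb Q}\|f_t-f_0\|^2\lesssim\lambda+1/n$. Next take $h=g$. Since $\langle f_0,g\rangle=0$ and $\langle f_0,T_Vg\rangle=\|g\|^2$,
$$
\mathbb E_{\mathbb Q}\langle f_{t_0},g\rangle\ge\lambda\big(\|g\|^2-C(\lambda+1/n)^{1/2}\big)-C/n .
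$$
Fix $\lambda$ small and then $n_0$ large. The right-hand side is then at least $4c_*$, for a constant $c_*>0$ independent of $n$.

Let $E=\{\langle f_{t_0},g\rangle\ge2c_*\}$. Since $\langle f_{t_0},g\rangle\le C$, we have $\mathbb Q(E)\ge c$. The bound on $\mathbb P(E)$ follows from (4.5) and $\mathbb Q(E)^2\le\mathbb P(E)\,\mathbb E\mathcal M^2$.

**Step 3: the cutoff.** Take $\chi=1$ on a ball of radius $R$. Then $\|(1-\chi_K)g\|\le[g]/R\le c_*$ for some $R$ independent of $n$. On $E$ we get $\langle\Pi(\chi_Kf_{t_0}),g\rangle\ge c_*$. This implies (4.3), because $\|g\|\lesssim1$ and the spectrum of $g$ lies in the annulus of (4.3). ∎

### 4.3 Localization of the flux

Let $A=\Pi\chi_K\Pi$, $R_\sigma=[\tilde T_\sigma,A]$, and
$$
\|h\|_*^2=\sum_k(1+|k|/K)^{s-1}|\hat h_k|^2 .
$$
The following lemma controls the nonlocal effect of the pressure. It is proved in Appendix A.

**Lemma 4.3.** *For smooth $h,h'\in H$ we have $\|Ah\|_*\lesssim\|h\|_*$ and*
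$$
\sum_\sigma\|R_\sigma h\|^2\lesssim K^s\|h\|^2,\qquad\Big|\sum_\sigma\langle h',[\tilde T_\sigma,R_\sigma]h\rangle\Big|\lesssim K^s\|h\|_*\|h'\|_* .
$$

*Proof of Proposition 4.1.* Take $Z=\mathbf 1_E/\mathbb P(E)$ and $K_0\ge N_0$. We condition on $E$ and restart the clock at $t_0$. Then $f$ still solves (4.1), $\|f_t\|\le1$, and $z=Af$ satisfies (4.3) at time zero. We must show that
$$
\mathbb E\int_0^{t_1}\!\!\int\chi_K^2\,\mathcal E_N(f)\,dx\,dt\ge c. \tag{4.6}
$$

**Step 1: a priori bounds.** For $M\ge K$, the product rule for increments gives
$$
\Phi_M(z)\le\Phi_M(\chi_Kf)\lesssim\int\chi_K^2\,\mathcal E_M(f)\,dx+K^s. \tag{4.7}
$$
The functional $\Phi_M$ is translation invariant, so (3.7) applies to $f$. Together with the energy identity, this yields
$$
\mathbb E\int_0^{t_1}\big(\Phi_M(z)+\nu\|\nabla z\|^2\big)\,dt\lesssim1. \tag{4.8}
$$
Split $\|f\|_*^2$ at the frequency $\sqrt n\,K$, and apply (3.7) to each dyadic shell above it. We obtain
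$$
K^s\,\mathbb E\int_0^{t_1}\|f\|_*^2\,dt\lesssim n^{\frac{s-1}2-1}+\sum_{j\ge0}\frac1{2^j\sqrt n}\lesssim n^{-1/2}. \tag{4.9}
$$

**Step 2: the localized balance.** In Itô's formula for $\langle z,m_Mz\rangle$, the noise contributes the drift
$$
\frac12\sum_\sigma\big\langle f,[\tilde T_\sigma,[\tilde T_\sigma,Am_MA]]f\big\rangle .
$$
Expand this by the Leibniz rule, and recall that $\bar\sigma(0)\cdot\nabla$ commutes with $T_\sigma$ and with $m_M$. This gives
$$
\frac d{dt}\mathbb E\langle z,m_Mz\rangle=\mathbb E\big[\langle z,(\mathcal Lm_M)z\rangle-2\nu\langle\nabla z,m_M\nabla z\rangle+\mathrm{Err}_M\big], \tag{4.10}
$$
where
$$
\begin{aligned}
\mathrm{Err}_M={}&\sum_\sigma\Big(2\langle R_\sigma f,[T_\sigma,m_M]z\rangle+\langle R_\sigma f,m_MR_\sigma f\rangle+\langle m_Mz,[\tilde T_\sigma,R_\sigma]f\rangle\Big)\\
&-2\nu\langle2\nabla\chi_K\cdot\nabla f+f\Delta\chi_K,\,m_Mz\rangle .
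\end{aligned}
$$
All these forms are continuous on $H^1$, so the expansion extends from smooth fields to $f$. By Theorem 3.1 and Lemma 4.3,
$$
|\mathrm{Err}_M|\lesssim K^{s/2}\Phi_M(z)^{1/2}+K^s\|f\|_*^2+\nu K\|\nabla f\| .
$$
Hence, by (4.8), (4.9) and the energy identity,
$$
\mathbb E\int_0^{t_1}|\mathrm{Err}_M|\,dt\lesssim n^{-1/2}\qquad\text{uniformly in }M\ge K.
$$

**Step 3: conclusion.** Let $M=nK/8$. The symbol $m_N-m_M$ lies between $0$ and $m_N$. It vanishes for $|k|\le M$, and it is at least $1/2$ on the annulus of (4.3).

Subtract (4.10) for $M$ from (4.10) for $N$. Using $\mathcal Lm_M\le0$, (3.4) and (4.8), we get, for $t\le t_1$ and $\Lambda\ge2$,
$$
c\le M^{-s}\,\mathbb E\Phi_M(z_t)+C\Lambda^2\,\mathbb E\int_0^{t_1}\Phi_N(z)\,dt'+\frac C\Lambda+Cn^{-1/2}.
$$
Average over $t\in[0,t_1]$. By (4.8), the first term on the right becomes $O(M^{-s}/t_1)=O(n^{1-s})$. Fix $\Lambda$ large and then increase $n_0$. It follows that $\mathbb E\int_0^{t_1}\Phi_N(z)\,dt\ge c$. Since $K^st_1=1/n$, (4.7) gives (4.6) after one more increase of $n_0$. ∎

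## 5 Proofs of the main results

In Sections 5.1–5.3 we prove Theorem 2.4. Put $N=1/r$. Statements made for large $N$ hold beyond a threshold depending only on $d,\alpha,\gamma,F$. If $S_4(r)>r^{2s-\gamma}$, there is nothing to prove. We may therefore assume
$$
S_4(1/N)\le N^{-2s+\gamma},\qquad U\le N^{s-1-\gamma},\qquad\nu N^{2\alpha}\le1. \tag{5.1}
$$

Apply to $(u,W,F)$ an independent, uniformly distributed element of the group generated by the translations and $\mathcal O$, and add this element to the initial $\sigma$-field. The result is a stationary solution with the same $S_p$ and $U$. So we may also assume that the law of $u_0$ is invariant under this group.

For $N^{1-\gamma/4}\le M\le N$, (3.8) and (5.1) give
$$
MS_3(1/M)\lesssim N(N/M)^2S_4(1/N)^{3/4}\le N^{1-3s/2+5\gamma/4}\le N^{-1/2}.
$$
By Lemma 3.2, for large $N$,
$$
\mathbb E\Phi_M(u)\asymp\varepsilon\qquad\text{for }N^{1-\gamma/4}\le M\le N. \tag{5.2}
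$$

### 5.1 Linearization

Let $K_1=\lceil N^{1-\gamma/8}\rceil$ and $T_*=4K_1^{-s}$, so that $1\le N^sT_*\le4N^{\gamma/4}$. Let $v$ solve (3.5) with the additional term $dF$ and with $v_0=u_0$. Put $w=u-v$.

**Lemma 5.1.** *We have $\mathbb E\langle w_t,m_Nw_t\rangle\lesssim N^{-s-\gamma}$ for all $t\le T_*$. Moreover, there is $T\in[\frac34T_*,T_*]$ with $\mathbb E\Phi_N(w_T)\lesssim N^{-\gamma}$.*

*Proof.* Let $y(t)=\mathbb E\langle w_t,m_Nw_t\rangle$. Then $\mathbb E\|w_t\|^2\le y(t)+N^{-s}\mathbb E\Phi_N(w_t)$.

We have $|k|m_N(k)\lesssim\min\{|k|,N\}$. By (3.8) and Hölder's inequality, the increments of $u\otimes u$ over distances at most $1/N$ are $O(US_4(1/N)^{1/4})$ in $L^2(\Omega\times\mathbb T^d)$. Therefore
$$
|\mathbb E\langle m_Nw,\mathrm{div}(u\otimes u)\rangle|\lesssim NUS_4(1/N)^{1/4}\big(\mathbb E\|w\|^2\big)^{1/2}\le N^{-3\gamma/4}\big(N^sy+\mathbb E\Phi_N(w)\big)^{1/2}.
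$$
Apply (3.6) to $w$, with $G=u\otimes u$ and $\iota=0$. Young's inequality gives
$$
y'+c\,\mathbb E\Phi_N(w)\le y/T_*+CN^{-3\gamma/2}N^sT_*,\qquad y(0)=0.
$$
By Gronwall's inequality,
$$
\sup_{t\le T_*}y(t)+\int_0^{T_*}\mathbb E\Phi_N(w)\,dt\lesssim N^{-3\gamma/2}N^sT_*^2\lesssim N^{-s-\gamma}.
$$
Both claims follow, since $T_*\ge N^{-s}$. ∎

Fix such a time $T$. By (5.2), there is $C_1=C_1(d,\alpha)$ such that, for large $N$,
$$
\mathbb E\int\mathcal E_N(v_T)\,dx\le C_1\varepsilon. \tag{5.3}
$$

### 5.2 A lower bound on the energy spectrum

By uniqueness for the linear equation, the law of $v_t$ is invariant under translations and under $\mathcal O$. Hence $\mathbb E[\hat v_k\otimes\overline{\hat v_{k'}}]=0$ for $k\ne k'$. The matrices $\Gamma_t(k)=\mathbb E[\hat v_k(t)\otimes\overline{\hat v_k(t)}]$ satisfy $\Gamma_t(Ok)=O\Gamma_t(k)O^{\mathsf T}$.

**Lemma 5.2.** *For large $N$, $K_1\le K\le N$ and $K^{-s}\le t\le T_*$,*
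$$
\Gamma_t(k)\ge c\,\varepsilon K^{-d-s}P_k\qquad\text{for all }k\in K\mathsf B_\rho\cap\mathbb Z^d.
$$

*Proof.* **Step 1: energy in the lower modes.** For $M\le K/2$,
$$
\Phi_M(u)\le M^{-2\alpha}\sum_{|k'|\le K/2}|k'|^2|\hat u_{k'}|^2+(2M/K)^s\,\Phi_{K/2}(u).
$$
Take $M$ to be a small constant times $K$, and use (5.2). The expectation of the sum is then at least $c\varepsilon K^{2\alpha}$. By Lemma 5.1, the same sum for $w$ has expectation $O(K^{2\alpha}N^{-\gamma})$. Thus, at all times in $[0,T_*]$,
$$
\sum_{|k'|\le K/2}|k'|^2\,\mathrm{tr}\,\Gamma(k')\gtrsim\varepsilon K^{2\alpha}. \tag{5.4}
$$

**Step 2: the noise feeds every polarization.** Let $k\in K\mathsf B_{2\rho}$, and let $e\in\mathbb C^d$ be a unit vector with $e\perp k$. If $k'=k+l$ satisfies $|k'|\le K/2$, then $q_l\gtrsim K^{-d-2\alpha}$ and $|P_lk|=|k||P_kk'|/|l|\gtrsim|P_kk'|$.

By the choice of $\rho$, we have $|P_kOk'|\gtrsim|k'|$ for all but at most two $O\in\mathcal O$. Furthermore,
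$$
\sum_{O\in\mathcal O}\langle e,\Gamma(Ok')e\rangle=\frac{|\mathcal O|}d\,\mathrm{tr}\,\Gamma(k')\ge4\,\mathrm{tr}\,\Gamma(k'),
$$
and each term is at most $\mathrm{tr}\,\Gamma(k')$. Averaging over $\mathcal O$ and using (5.4), we obtain
$$
\sum_{l:\,|k+l|\le K/2}q_l|P_lk|^2\langle e,\Gamma(k+l)e\rangle\ge c_1\varepsilon K^{-d}. \tag{5.5}
$$

**Step 3: a barrier.** By Itô's formula,
$$
\begin{aligned}
\frac d{dt}\langle e,\Gamma(k)e\rangle\ge{}&\sum_lq_l|P_lk|^2\Big(\langle e,\Gamma(k+l)e\rangle-\mathrm{Re}\langle P_{k+l}e,\Gamma(k)e\rangle\Big)\\
&-2\nu|k|^2\langle e,\Gamma(k)e\rangle,
\end{aligned}
$$
and each $\Gamma(k)$ is $C^1$ in time. Fix a smooth function $\omega_1$ with values in $[0,1]$, equal to 1 on $\mathsf B_\rho$ and supported in $\mathsf B_{2\rho}$. For $\lambda>0$ and $0\le\tau\le K^{-s}$, put
$$
\Theta_\tau(k)=\Gamma_{t-K^{-s}+\tau}(k)-\lambda\tau\,\omega_1(k/K)P_k .
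$$
Suppose that at some time $\tau$ all these matrices are nonnegative, and that $\Theta_\tau(k)e=0$ for some $k,e$ as in Step 2. Then (5.5) and (1.3) give
$$
\begin{aligned}
\frac d{d\tau}\langle e,\Theta_\tau(k)e\rangle&\ge c_1\varepsilon K^{-d}-\lambda\tau\sum_lq_l|k|^2\Big|\omega_1\Big(\frac{k+l}K\Big)-\omega_1\Big(\frac kK\Big)\Big|-2\nu|k|^2\lambda\tau-\lambda\\
&\ge c_1\varepsilon K^{-d}-C\lambda .
\end{aligned}
$$
This is positive if $\lambda=c\,\varepsilon K^{-d}$ with $c$ small.

Only the finitely many matrices with $k\in K\mathsf B_{2\rho}$ could become negative. On $k^\perp$, each of them has a derivative that is positive definite on its kernel, so nonnegativity persists beyond the time $\tau$. Since $\Theta_0\ge0$, we conclude that $\Theta_{K^{-s}}\ge0$. ∎

### 5.3 Proof of Theorem 2.4

**Step 1: one weight at each scale.** Let $n\ge n_0$, and let $K$ be an integer with $K_1\le K\le N/(2n)$. Take $f_0,Z,B,t_0,t_1$ and $\mathcal R$ from Proposition 4.1. For $\tau\in[0,t_1]$ put $t'=T-\tau-t_0$; then $t'\ge K^{-s}$.

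For $y\in\mathbb T^d$, let $Z^y$ be the function $Z$ evaluated on the shifted noise $W(t'+\cdot\,,y+\cdot)-W(t',y+\cdot)$. Define
$$
Y^{K,\tau}(x)=\|\chi_K\|^{-2}\int Z^y\,\chi_K^2\big(x-X_{t',T}(y)\big)\,dy .
$$
Since the flow preserves measure, $0\le Y^{K,\tau}\le B$.

The law of $(Z^y,X_{t',T-\tau}(y)-y)$ does not depend on $y$. So for every bounded measurable $\psi$,
$$
\mathbb E\int Z^y\,\psi\big(X_{t',T-\tau}(y)\big)\,dy=\int\psi\,dx.
$$
Apply this with $\psi=\|\chi_K\|^{-2}\chi_K^2(x-X_{T-\tau,T}(\cdot))$. This function has integral one and is independent of the noise before time $T-\tau$. We obtain, for every $x$,
$$
\mathbb E\big[Y^{K,\tau}(x)\ \big|\ \text{increments of }W\text{ on }[T-\tau,T]\big]=1. \tag{5.6}
$$

**Step 2: the weight is correlated with the flux.** Write $v_T=v'_T+v''_T$. Here $v'$ solves (3.5) with the value $v_{t'}$ at time $t'$, and $v''$ solves the forced equation with the value zero at time $t'$.

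Reversing the sign of the increments of $F$ after $t'$ reverses the sign of $v''$, and changes neither $v'$ nor $W$. So the cross term has mean zero, and
$$
\mathbb E\Big[Z^y\!\int\chi_K^2\big(x-X_{t',T}(y)\big)\,\mathcal E_N(v_T)\,dx\Big]\ge\mathbb E\,\mathcal B_y(v_{t'}).
$$
Here $\mathcal B_y(h)$ denotes the left-hand side computed for the solution of (3.5) with the deterministic value $h$ at time $t'$. We have used that $v_{t'}$ is independent of the later increments of $W$.

The form $\mathcal B_y$ is a bounded nonnegative quadratic form on $H$, and $\mathcal B_y(f_0(\cdot-y))=\mathcal R(\tau)$. By Lemma 5.2,
$$
\mathbb E[v_{t'}\otimes v_{t'}]\ge c\,\varepsilon K^{-d-s}f_0(\cdot-y)\otimes f_0(\cdot-y)
$$
as operators on $H$. Hence $\mathbb E\,\mathcal B_y(v_{t'})\ge c\,\varepsilon K^{-d-s}\mathcal R(\tau)$. Since $\|\chi_K\|^2\asymp K^{-d}$, this and (5.3) give
$$
c\,\varepsilon K^{-s}\mathcal R(\tau)\le\mathbb E\int Y^{K,\tau}\mathcal E_N(v_T)\,dx\le BC_1\varepsilon. \tag{5.7}
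$$

In particular $\mathcal R\lesssim BK^s$. For a small constant $c_2$, the times $\tau\le c_2K^{-s}/B$ therefore contribute at most half of $\int_0^{t_1}\mathcal R$. So there is a deterministic $\tau(K)\in[c_2K^{-s}/B,\,t_1]$ with
$$
\mathcal R(\tau(K))\gtrsim1/t_1=nK^s .
$$
By (5.7), we can now fix $n=n(d,\alpha)$ so large that
$$
\mathbb E\int Y^{K,\tau(K)}\mathcal E_N(v_T)\,dx\ge3C_1\varepsilon. \tag{5.8}
$$
This also fixes $B=B(d,\alpha)$.

**Step 3: many scales.** Fix an integer $\Lambda\ge2n$ with $2\Lambda^{-s}\le c_2/B$. Let $K_j=\Lambda^{j-1}K_1$, and let $J$ be the largest index with $\Lambda K_J\le N$. For large $N$,
$$
J\ge\frac{\gamma\log N}{16\log\Lambda}.
$$
Put $Y_j=Y^{K_j,\tau(K_j)}$. For $i>j$, the weight $Y_i$ depends only on the increments of $W$ on
$$
[T-2K_i^{-s},T]\subset[T-\tau(K_j),T].
$$
By (5.6), for each $x$ the sequence $Y_J(x)-1,\dots,Y_1(x)-1$ consists of martingale differences bounded by $B$.

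Let $\bar Y=J^{-1}\sum_jY_j$ and $\Xi=\{\bar Y>2\}\subset\Omega\times\mathbb T^d$. The Azuma–Hoeffding inequality gives
$$
(\mathbb P\otimes dx)(\Xi)\le e^{-J/(2B^2)}\le N^{-2\delta_1},\qquad\delta_1=\frac\gamma{64B^2\log\Lambda}.
$$
On the other hand, (5.8) and (5.3) imply
$$
3C_1\varepsilon\le\mathbb E\int\bar Y\,\mathcal E_N(v_T)\,dx\le2C_1\varepsilon+B\,\mathbb E\int\mathbf 1_\Xi\,\mathcal E_N(v_T)\,dx .
$$
We have $\mathcal E_N(v_T)\le2\mathcal E_N(u_T)+2\mathcal E_N(w_T)$. By Lemma 5.1, for large $N$,
$$
\mathbb E\int\mathbf 1_\Xi\,\mathcal E_N(u_T)\,dx\ge\frac{C_1\varepsilon}{4B}. \tag{5.9}
$$
Finally, by the inequalities of Jensen and Cauchy–Schwarz,
$$
N^{2s}S_4(1/N)\ge\mathbb E\int\mathcal E_N(u_T)^2dx\ge\Big(\frac{C_1\varepsilon}{4B}\Big)^2N^{2\delta_1}\ge N^{\delta_1}
$$
for large $N$. This proves Theorem 2.4. ∎

### 5.4 Proofs of Theorems 2.2 and 2.3

Write $b=s-1=1-2\alpha$. By Lemma 3.3, for small $r$,
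$$
S_2(r)\le r^{-b}\ \text{ and }\ S_4(r)\ge r^{2s-\delta_1}\quad\Longrightarrow\quad\mathrm{Fl}(r)\ge\min\{r^{-b/2},\,c\,\varepsilon^{-2}r^{-\delta_1}\}. \tag{5.10}
$$

*Proof of Theorem 2.2.* Take $\gamma=b/4$ in Theorem 2.4, and let $\delta=\frac12\min\{\delta_1,b^2\}$.

If $U\le L$, then $U\le r^{-(b-\gamma)}$ and $S_2(r)\le4L^2\le r^{-b}$ for all small $r$. Part (ii) follows from Theorem 2.4 and (5.10).

For part (i), let $\nu$ be small, and suppose that $\mathrm{Fl}(r)\le r_\nu^{-\delta}$ on $[r_\nu,r_\nu^b]$. Then $\mathrm{Fl}(r)\le r^{-b/2}$ on this interval. By (3.9), $S_2(r_\nu)\le\varepsilon r_\nu^s$, so Lemma 3.3 applies at $r_\nu$.

If its conclusion holds at a scale $r\le r_\nu^b/2$, then (3.8) gives $S_2(2r)\le C\varepsilon r^s\le(2r)^{-b}$, so the lemma applies at $2r$ as well. By induction, $S_2(r)\lesssim\varepsilon r^s$ at some $r\in(r_\nu^b/2,r_\nu^b]$. At this scale, (3.9) gives
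$$
U\le Cr^{-1}S_2(r)^{1/2}\mathrm{Fl}(r)^{1/4}\le C\varepsilon^{1/2}r_\nu^{-\alpha b-\delta/4}\le r_\nu^{-(b-\gamma)},
$$
because $\alpha b+\delta/4<3b/4$.

Theorem 2.4 at the scale $r_\nu$ now yields $\mathrm{Fl}(r_\nu)\ge\varepsilon^{-2}r_\nu^{-\delta_1}$. For small $\nu$ this contradicts our supposition. Hence the supremum in (i) is at least $r_\nu^{-\delta}\ge\nu^{-\delta}$. ∎

*Proof of Theorem 2.3.* Take $\gamma=(1-3\alpha)/2$, so that $b-\gamma=\alpha+\gamma$, and let $\delta=\delta_1/2$.

Suppose that $S_4(r)<r^{2s-\delta_1}$ at a small scale $r\ge r_\nu$. Then (3.9) gives $U\le Cr^{-\alpha-\gamma/4}\le r^{-(b-\gamma)}$, which contradicts Theorem 2.4. So $S_4(r)\ge r^{2s-\delta_1}$, and (i) follows.

Part (ii) follows from (5.10). If $r\le\nu^{1/2}$, then $S_2(r)\le\varepsilon\le r^{-b}$ by (3.9), provided $r_0$ is small.

Finally,
$$
\mathbb E\int|\nabla u|^4dx\ge r_\nu^{-4}S_4(r_\nu)\ge\nu^{-2}r_\nu^{-\delta_1}\ge\varepsilon^{-2}r_\nu^{-\delta_1}\big(\mathbb E\|\nabla u\|^2\big)^2 .
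$$
This gives (iii) after decreasing $r_0$. ∎

## Appendix A. Proofs of Theorem 3.1 and Lemma 4.3

*Proof of Theorem 3.1.* **The upper bound.** If $|k|\le N/2$, only the terms with $|l|\ge N/2$ contribute to (3.2), and their sum is $O(|k|^2N^{-2\alpha})$.

Let $|k|>N/2$. For $|l|\le|k|/2$, use the bound on $\nabla m$. For $|l|>|k|/2$, use $|P_lk|\le\min\{|k|,|k+l|\}$ and $m(z)\le(2/|z|)^s$. In both cases,
$$
|P_lk|^2|m_N(k+l)-m_N(k)|\lesssim N^s|k|^{1-s}\min\{|l|,|k|\}. \tag{A.1}
$$
Now (3.2) follows from (1.3).

**The lower bound for $|k|\le N$.** The matrix $\mathcal Lm_N(k)$ is real and symmetric. It is enough to take $k\ne0$ and test with real unit vectors $e\perp k$.

Here $m_N(k)=1$, so all terms of $-\langle e,\mathcal Lm_N(k)e\rangle$ are nonnegative. Keep those $l$ with $|l|\ge10N$ that make an angle of at least $\pi/8$ with the lines spanned by $k$ and by $e$. For them, $|P_lk|\gtrsim|k|$, $|P_{k+l}e|\gtrsim1$ and $m_N(k+l)\le1/2$. Their weights $q_l$ add up to at least $cN^{-2\alpha}$. This proves (3.3) in this range.

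**The lower bound for $|k|>N$.** Put $\xi=k/|k|$, $R=|k|/N>1$ and $m^R(z)=R^sm(Rz)$. Then $N^{-s}\langle e,\mathcal Lm_N(k)e\rangle$ is the Riemann sum, with mesh $1/|k|$, of $I[m^R]$, where
$$
I[\psi]=\int_{\mathbb R^d}\frac{|P_z\xi|^2\,|P_{\xi+z}e|^2}{|z|^{d+2\alpha}}\big(\psi(\xi+z)-\psi(\xi)\big)\,dz .
$$
By (A.1), the integrands are bounded by $C\min\{|z|,1\}|z|^{-d-2\alpha}$. They are equicontinuous away from $0$ and $-\xi$, uniformly in $R,\xi,e$. So the Riemann sums converge uniformly as $|k|\to\infty$, and it suffices to prove $I[m^R]\le-c$.

Set $w=\xi+z$. Since $|P_z\xi|=|P_\xi w|/|w-\xi|$, the kernel of $I$ is
$$
\mathcal J(w)=\frac{|P_\xi w|^2\,|P_we|^2}{|w-\xi|^{d+2+2\alpha}} .
$$
It is positive almost everywhere. For radial $\psi$, the value $I[\psi]$ does not depend on $(\xi,e)$.

Under the inversion $w^*=w/|w|^2$ we have $|w^*-\xi|=|w-\xi|/|w|$, and hence $\mathcal J(w^*)\,dw^*=|w|^{-d-s}\mathcal J(w)\,dw$. Therefore
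$$
I\big[|\cdot|^{-s}\big]=-\int_{|w|>1}\mathcal J(w)\big(1-|w|^{-s}\big)\big(1-|w|^{-d}\big)\,dw<0 .
$$
By (3.1), $m^R$ is an average of the functions $\psi_\varrho(w)=\min\{R^s,\varrho^s|w|^{-s}\}$ over $\varrho\in[1,2]$. There are two cases.

- If $\varrho\le R$, then $\psi_\varrho\le\varrho^s|\cdot|^{-s}$, with equality at $\xi$. So $I[\psi_\varrho]\le I[|\cdot|^{-s}]$.
- If $\varrho>R$, then $\psi_\varrho$ attains its maximum $R^s$ at $\xi$, and $\psi_\varrho\le1/2$ for $|w|\ge4$. So $I[\psi_\varrho]\le-\frac12\int_{|w|\ge4}\mathcal J$.

Thus $I[m^R]\le-c$, and (3.3) follows. The last assertions of the theorem follow from (3.2), (3.3) and $0\le m_N\le1$. ∎

*Proof of Lemma 4.3.* Since $\chi$ is smooth,
$$
\sum_\eta|\widehat{\chi_K}(\eta)|\,(1+|\eta|/K)^2\lesssim1. \tag{A.2}
$$
Young's inequality for convolutions gives $\|Ah\|_*\lesssim\|h\|_*$.

**The first commutator.** Let $\sigma$ be any smooth divergence free field and $\psi$ a smooth real function. On $H$,
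$$
[T_\sigma,\Pi\psi\Pi]=\Pi(\sigma\cdot\nabla\psi)\Pi+G+G^*,\qquad Gh=\Pi\big(\psi\,(I-\Pi)(\sigma\cdot\nabla h)\big). \tag{A.3}
$$
Here $(I-\Pi)(\sigma\cdot\nabla h)=\nabla\pi$, where $\pi$ has zero mean and
$$
\Delta\pi=\mathrm{div}(h\cdot\nabla\sigma)=\mathrm{div}\,\mathrm{div}(\sigma\otimes h).
$$
Thus $\|\nabla\pi\|\lesssim\|\nabla\sigma\|_\infty\|h\|$ and $\|\pi\|\lesssim\|\sigma\|_\infty\|h\|$. Since $\Pi(\psi\nabla\pi)=-\Pi(\pi\nabla\psi)$, we get
$$
\|G\|\lesssim\min\big\{\|\psi\|_\infty\|\nabla\sigma\|_\infty,\ \|\nabla\psi\|_\infty\|\sigma\|_\infty\big\}. \tag{A.4}
$$
Apply this to $\tilde\sigma$ and $\chi_K$. On the support of $\chi_K$ we have $|\tilde\sigma|\lesssim\sqrt{q_l}\min\{|l|/K,1\}$. Hence $\|R_\sigma\|\lesssim\sqrt{q_l}\min\{|l|,K\}$, and the first estimate follows from (1.3).

**Reduction of the second commutator.** Let $\partial_\sigma=\bar\sigma(0)\cdot\nabla$. It commutes with $T_\sigma$ and with $\Pi$, so
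$$
[\tilde T_\sigma,R_\sigma]=[T_\sigma,[T_\sigma,A]]-2[T_\sigma,\Pi(\partial_\sigma\chi_K)\Pi]+\Pi(\partial_\sigma^2\chi_K)\Pi .
$$
Apply (A.3) to the middle term. By (A.4), the operators $G$ that arise have total norm at most $C\sum_{|l|\le K}q_lK|l|\lesssim K^s$. Also
$$
\sum_\sigma|(\tilde\sigma\cdot\nabla)^2\chi_K|\le\sum_\sigma|\tilde\sigma|^2|\nabla^2\chi_K|\lesssim K^s .
$$
Up to an operator of norm $O(K^s)$, the sum $\sum_\sigma[\tilde T_\sigma,R_\sigma]$ therefore equals
$$
\mathcal K=\sum_\sigma\Big([T_\sigma,[T_\sigma,A]]-\Pi\big((\sigma\cdot\nabla)^2\chi_K\big)\Pi\Big).
$$

**The symbol of $\mathcal K$.** Let $\eta=k'-k$. The matrix element of $\mathcal K$ from the mode $k$ to the mode $k'$ is $\widehat{\chi_K}(\eta)\sum_{l,a}q_l\,\kappa_{l,a}$. With
$$
\tau=a\cdot k,\qquad\tau'=a\cdot k',\qquad Q=I-P_{k+l},\qquad Q'=I-P_{k'+l},
$$
we have
$$
\begin{aligned}
\kappa_{l,a}&=P_{k'}\big[-\tau'^2P_{k'+l}P_{k'}-\tau^2P_kP_{k+l}+2\tau\tau'P_{k'+l}P_{k+l}+(\tau'-\tau)^2\big]P_k\\
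&=P_{k'}\big[\tau'^2Q'P_{k'}+\tau^2P_kQ+2\tau\tau'(Q'Q-Q'-Q)\big]P_k .
\end{aligned}
$$
Let $e\perp k$ and $e'\perp k'$ be unit vectors, and put $g=\tau Qe$ and $g'=\tau'Q'e'$. Then
$$
\langle e',\kappa_{l,a}e\rangle=\langle g',\tau'P_{k'}e\rangle+\langle\tau P_ke',g\rangle+2\langle g',g\rangle-2\langle g',\tau e\rangle-2\langle\tau'e',g\rangle. \tag{A.5}
$$

Since $a\perp l$, we have $|\tau|\le\min\{|k|,|k+l|\}$, and likewise for $\tau'$. By (1.2),
$$
|g|+|g'|\lesssim\min\{|l|,|k|+|k'|\},
$$
$$
|\tau-\tau'|+(|\tau|+|\tau'|)\big(\|Q-Q'\|+\|P_k-P_{k'}\|\big)\lesssim|\eta| .
$$
We also have $Qg=g$, $Q'g'=g'$, $P_ke=e$ and $P_{k'}e'=e'$. Hence each of the five inner products in (A.5) equals $\langle g',g\rangle+O(|\eta|(|g|+|g'|))$. Their coefficients add up to zero. By (1.3),
$$
\begin{aligned}
\sum_{l,a}q_l\|\kappa_{l,a}\|&\lesssim|\eta|\,(|k|+|k'|)^{s-1}\\
&\lesssim K^s\Big(1+\frac{|\eta|}K\Big)^2\Big(1+\frac{|k|}K\Big)^{\frac{s-1}2}\Big(1+\frac{|k'|}K\Big)^{\frac{s-1}2}.
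\end{aligned}
$$
Together with (A.2) and Young's inequality, this gives $|\langle h',\mathcal Kh\rangle|\lesssim K^s\|h\|_*\|h'\|_*$. ∎
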